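\documentclass[12pt]{amsart}
\usepackage{amssymb}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\newcommand{\bG}{\mathbf G}
\newcommand{\bT}{\mathbf T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\mexp}{\mathsf e}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{hyp}[thm]{Hypothesis}
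\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\title[A reciprocity law for characters]{A reciprocity law for local character expansions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 22E50, 22E35; Secondary 11F70}
\keywords{Local character expansion, supercuspidal representation, automorphic form, twin building}

\begin{document}
\begin{abstract}
Let $G$ be a split semisimple group over $\mathbb F_q((t))$, of large characteristic.
We express the local character expansion of every irreducible representation $\pi$ of $G$
in terms of automorphic forms on the projective line.
Finite reductive groups act on the forms that have component $\pi$ at $0$ and tame level at $\infty$.
Up to sign, the Alvis--Curtis duals of the resulting characters are the values
of the expansion of $\pi$, continued to depth zero.
This determines all the coefficients of the expansion, and gives a formula for the character
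at all elements deeper than $\pi$.
For $\PGL_N$, in every characteristic, it computes the expansion of a supercuspidal character
from local systems on $\mathbb G_m$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\addtocounter{section}{-1}
\section{Introduction}

\subsection{History}
Let $\pi$ be an irreducible smooth representation of a reductive group $G$
over a non-Archimedean local field, and $\Theta_\pi$ its character.
Howe \cite{Howe} and Harish-Chandra \cite{HC} found, in characteristic zero,
that near the identity there is an expansion
\begin{equation}\label{eq:lce}
\Theta_\pi\circ\exp=\sum_{\cO}c_{\cO}(\pi)\,\hat\mu_{\cO}
\end{equation}
in Fourier transforms of nilpotent orbital integrals.
When the residual characteristic $p$ is large, Waldspurger \cite{Wa} and DeBacker \cite{De1} proved
that such an expansion is valid on all elements whose depth exceeds that of $\pi$.
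DeBacker's result covers local fields of positive characteristic as well.

The coefficients are harder to understand.
The leading ones are dimensions of degenerate Whittaker models \cite{MW},
and, for a discrete series representation, the coefficient of the zero orbit is essentially the formal degree.
In depth zero, Barbasch and Moy \cite{BM} showed how to obtain all of them from
characters of finite reductive groups.
For $\GL_N$, Henniart and Vign\'eras \cite{HV} read \eqref{eq:lce} as a comparison of $\pi$
with certain depth-zero representations, and Nevins \cite{Ne} has a result in the same spirit for $\SL_2$.

In positive depth, the formulas of Adler and Spice \cite{AS} for tame supercuspidal characters,
and their successors \cite{Sp1,Sp2,FKS}, work outward from the inducing data.
Close to the identity they leave a Fourier transform of an orbital integral
(see \cite[Corollary 6.7]{AS}, and also \cite{KM}).
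Recursive procedures for going further are given in \cite{Sp2,Ts2}.
The answers can involve point counts on curves \cite{Ts1}, so no elementary expression is to be expected.
It remains to say what the numbers $c_{\cO}(\pi)$ count.

The answer given here is global.
Automorphic forms on $\mathbb P^1$ with one wild and one tame point appear in the work of
Gross \cite{Gr}, Heinloth--Ng\^o--Yun \cite{HNY}, Yun \cite{Yun} and Gan--Harris--Sawin \cite{GHS};
see \cite{Fu} for recent counting results, and \cite{BK} for the case of two tame points.
The trace formula leads one to expect that local characters determine the number of such forms.
We prove that the forms in turn determine the whole local character expansion, by a simple explicit rule.
The duality in that rule is of the kind that occurs, for other reasons, in \cite{BBK,DW,Ch}.

\subsection{Outline of this paper}
Let $\bG$ be a split semisimple group of rank $n$ over $k=\mathbb F_q$, and put $G=\bG(k((t)))$.
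Let $\cS$ be the space of compactly supported smooth automorphic functions for $\bG$ over $k(t)$
that are unramified outside $\{0,\infty\}$.
A point $y$ of the standard apartment determines a parahoric subgroup at each of $0$ and $\infty$,
and the two have the same reductive quotient $L_y$.
Take the vectors in $\sum_i(-1)^i\Ext^i_G(\pi,\cS)$ that are fixed by the pro-unipotent radical at $\infty$,
and let $a_{\pi,y}$ be the character of $L_y$ on the dual of this virtual space.
For supercuspidal $\pi$ only $i=0$ contributes, and $a_{\pi,y}$ is the character of a space of cusp forms.

Suppose that $p$ is large. The right-hand side of \eqref{eq:lce} then defines a distribution
$\Theta^\flat_\pi$ on the set of all topologically unipotent elements.
Unless $\pi$ has depth zero, this set is larger than the one on which the expansion is known to represent $\Theta_\pi$.
Our main result, Theorem \ref{thm:main}, says that
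\begin{equation}\label{eq:intro}
\frac{\Theta^\flat_\pi([uG_{y,0+}])}{\meas(G_{y,0+})}=(-1)^n\,(Da_{\pi,y})(u)
\qquad\text{for all unipotent $u\in L_y$,}
\end{equation}
where $D$ is Alvis--Curtis duality and brackets denote a characteristic function.
These equations determine every $c_{\cO}(\pi)$.
They also yield a formula for $\Theta_\pi$ on all elements deeper than $\pi$.
At a regular elliptic element $\gamma$ of this kind, it reads
\[
\Theta_\pi(\gamma)=\sum_{\gamma\sigma=\sigma}(-1)^{\dim\sigma}a_{\pi,\sigma}(\gamma),
\]
the sum being over facets of the building.
Nothing is assumed about how $\pi$ is constructed.
If it is compactly induced, then $a_{\pi,y}$ is a finite sum of characters induced from the inducing datum
(Lemma \ref{lem:cusp}), and no orbital integral remains.

One case of \eqref{eq:intro} resembles Ehrhart--Macdonald reciprocity.
The dimension of the space of vectors in $\pi$ fixed by the $m$th congruence subgroup of a pro-$p$ Iwahori subgroup
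is a polynomial in $q^m$ for large even $m$.
For supercuspidal $\pi$, the value of this polynomial at $m=0$ is $(-1)^n$ times the dimension of a space of cusp forms
(Corollary \ref{cor:ehrhart}).
For $\PGL_N$ no restriction on $p$ is needed, and the coefficients of every supercuspidal representation,
however wild, are given by a sum over local systems on $\mathbb G_m$ (Corollary \ref{cor:pgl}).

After fixing notation in \S\ref{sec:notation}, we define $a_{\pi,y}$ in \S\ref{sec:forms}.
In \S\ref{sec:vanishing} we compute it as the compactly supported cohomology of a sheaf on a cone in the apartment,
using the resolutions of Schneider and Stuhler \cite{SS},
and show that everything outside a bounded set contributes nothing.
The resulting finite formula involves $\Theta_\pi$ only on arbitrarily small neighbourhoods of unipotent elements.
It follows, in \S\ref{sec:germ}, that the unipotent values of $a_{\pi,y}$ depend only on the germ of $\Theta_\pi$ at the identity.
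In \S\ref{sec:zero} we compute $a_{\pi,y}$ in depth zero, where the duality appears.
All of this is valid for every $p$.
Large $p$ enters only in \S\ref{sec:full}, to show that each germ is a combination of depth-zero germs.

\subsection{Future goals}
Our results have three limitations.
The method needs a global curve, so we prove nothing over $p$-adic fields of characteristic zero;
one may hope to reach them by transfer.
We treat only split semisimple groups.
Finally, we say nothing about elements of depth at most that of $\pi$.
We expect the values of $a_{\pi,y}$ at non-unipotent elements to describe the expansions of $\Theta_\pi$
about other elements of finite order prime to $p$, but we do not prove this.

\section{Notation and preliminaries}\label{sec:notation}

\subsection{Generalities}
Let $k$ be a field with $q$ elements and characteristic $p$.
Let $\bG$ be a non-trivial split connected semisimple $k$-group of rank $n$, and $\bT$ a split maximal torus.
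Write $h$ for the largest Coxeter number of a simple factor, so that all roots have height at most $h-1$.
Put
\[
F=k((t)),\qquad G=\bG(F),\qquad G'=\bG(k((t^{-1}))),\qquad \Gamma=\bG(k[t,t^{-1}]).
\]
Representations are smooth and complex, and $[S]$ is the characteristic function of a set $S$.

\subsection{Buildings and filtrations}
Let $\cB$ be the building of $G$ and $\cA=X_*(\bT)\otimes\mathbb R$ the apartment of $\bT$.
Facets are relatively open, and $\sigma\le\tau$ means $\sigma\subseteq\bar\tau$.
An affine root is a function $\psi=\alpha+j$ on $\cA$, where $\dot\psi=\alpha$ is a root and $j\in\mathbb Z$.
If $x_\alpha$ parametrizes the root group of $\alpha$, then we put $U_\psi=x_\alpha(kt^j)\subseteq\Gamma$.

We write $G_x$ for the parahoric subgroup at $x\in\cB$, and $G_{x,r}$, $G_{x,r+}$ for the Moy--Prasad subgroups \cite{MP}.
For $x\in\cA$ and $r\ge0$, we have $U_\psi\subseteq G_{x,r}$ exactly when $\psi(x)\ge r$.
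For an integer $e\ge0$, the group $G_{x,e+}$ depends only on the facet $\sigma$ of $x$, and we also denote it by $G_{\sigma,e+}$.
If $\sigma\le\tau$, then $G_{\sigma,e+}\subseteq G_{\tau,e+}$.
The set $G_{r+}=\bigcup_xG_{x,r+}$ is open, closed and invariant under conjugation.
We use the analogous notation in the Lie algebra $\fg$ of $G$.

\subsection{Representations and characters}
The character $\Theta_\pi$ of a representation $\pi$ of finite length is regarded as a distribution,
and as a function on the regular semisimple set.
We say that $\pi$ has depth at most $e$ if all its irreducible subquotients do.
We write $\theta_{\pi,x}$, or $\theta_{\pi,\sigma}$, for the character of $G_x/G_{x,0+}$ on $\pi^{G_{x,0+}}$.
These notations extend to \emph{combinations}, by which we mean finite complex linear combinations of irreducible representations.

Let $e\ge0$ be an integer, let $\pi$ have finite length and depth at most $e$, and put $V_\sigma=\pi^{G_{\sigma,e+}}$.
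We use two facts.
\begin{enumerate}
\item[(R1)] The oriented chain complex $C_i=\bigoplus_{\dim\sigma=i}V_\sigma$, whose differential comes from
the inclusions $V_\tau\subseteq V_\sigma$ for $\sigma\le\tau$, is a resolution of $\pi$
(\cite[\S II.3]{SS}, \cite[Theorem 2.4]{MS}).
It is projective, since stabilizers of facets are compact and open.
\item[(R2)] Suppose that $e=0$, that $K\subseteq G_{0+}$ is a compact open subgroup, and that $f\in C_c^\infty(K)$.
Then
\[
\Theta_\pi(f)=\int_Kf(\gamma)\sum_{\sigma\subseteq\Sigma,\ \gamma\sigma=\sigma}(-1)^{\dim\sigma}\theta_{\pi,\sigma}(\gamma)\,d\gamma
\]
for all sufficiently large $K$-stable finite convex subcomplexes $\Sigma$ of $\cB$ \cite[Proposition 4.1]{MS}.
(An element of $G_{0+}$ that stabilizes $\sigma$ lies in the parahoric subgroup of $\sigma$,
and has unipotent image in its reductive quotient.)
\end{enumerate}

Let $L$ be the group of $k$-points of a split reductive $k$-group, and $\theta$ a class function on $L$.
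Its \emph{Alvis--Curtis dual} is
\begin{equation}\label{eq:D}
(D\theta)(l)=\sum_{P\ni l}(-1)^{r(P)}\frac1{|U_P|}\sum_{u\in U_P}\theta(lu).
\end{equation}
Here $P$ runs over the parabolic subgroups containing $l$, with unipotent radical $U_P$,
and $r(P)$ is the semisimple rank of $P/U_P$.
On representations, $DV=\sum_P(-1)^{r(P)}\Ind_P^LV^{U_P}$, the sum now being over standard parabolic subgroups.
The operator $D$ is an involution \cite[Chapter 8]{DM}.
By \eqref{eq:D}, the values of $D\theta$ at unipotent elements depend only on those of $\theta$.

\subsection{Hypotheses}
The following is needed only in \S\ref{sec:full}, and only where we say so.

\begin{hyp}\label{hyp}
There is a non-degenerate invariant form on $\fg$, defining a Fourier transform for which
$\fg_{x,r}$ and $\fg_{x,(-r)+}$ annihilate each other.
There are finitely many nilpotent orbits $\cO$, each stable under $(F^\times)^2$.
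Their orbital integrals $\mu_\cO$ converge, and $\mu_\cO([t^{-2}S])=q^{\dim\cO}\mu_\cO([S])$ for compact open $S$.
Moreover:
\begin{enumerate}
\item There is an equivariant, measure-preserving homeomorphism $\mexp\colon\fg_{0+}\to G_{0+}$ that,
for all $x\in\cB$ and $r>0$, carries $\fg_{x,r}$ onto $G_{x,r}$,
and the cosets of $\fg_{x,r+}$ in it onto cosets of $G_{x,r+}$.
\item If $\pi$ is irreducible of depth $d$, then
$\Theta_\pi\circ\mexp=\sum_\cO c_\cO(\pi)\hat\mu_\cO$ as distributions on $\fg_{d+}$, for some constants $c_\cO(\pi)$.
\item For each $s\in\mathbb R$ and each $\cO$, there are $x\in\cB$ and $X\in\fg_{x,s}$ such that
$\cO$ is the unique nilpotent orbit of least dimension that meets $X+\fg_{x,s+}$.
\end{enumerate}
\end{hyp}

Hypothesis \ref{hyp} holds when $p$ exceeds a constant depending only on the root datum of $\bG$.
See \cite{Mc} for convergence, \cite[Appendix C]{BKV} for (1), \cite[Theorem 3.5.2]{De1} for (2), and \cite[\S5]{De2} for (3).
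Under the hypothesis, we let $\Theta_\pi^\flat$ be the invariant distribution on $G$ that vanishes off $G_{0+}$
and satisfies $\Theta_\pi^\flat\circ\mexp=\sum_\cO c_\cO(\pi)\hat\mu_\cO$ on all of $\fg_{0+}$.

\section{Automorphic forms on the projective line}\label{sec:forms}

Fix $y\in\cA$.
Let $G'_y$ be the parahoric subgroup of $G'$ that contains $\bT(k[[t^{-1}]])$
and contains $U_\psi$ exactly when $\psi(y)\le0$.
Let $G'_{y,0+}$ be its pro-unipotent radical. Put
\[
\Gamma_y=\Gamma\cap G'_y,\qquad\Gamma_y^+=\Gamma\cap G'_{y,0+},\qquad
L_y=\langle\bT(k),\,U_\psi:\psi(y)=0\rangle.
\]
Then $U_\psi\subseteq\Gamma_y^+$ when $\psi(y)<0$.
Choose a positive system among the affine roots that vanish at $y$,
and let $\cD\subseteq\cA$ be the closed cone on which its members are non-negative.

We need the following standard consequences of the Birkhoff decomposition, that is,
of the action of $\Gamma$ on the twin building of $G$ and $G'$
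(see \cite[Chapters 6 and 8]{AB}, \cite[\S3]{CM}, and \cite{So}).
\begin{enumerate}
\item[(T1)] We have $G'=\Gamma G'_y$ and $\Gamma_y=L_y\ltimes\Gamma_y^+$.
The group $L_y$ maps isomorphically onto both $G_y/G_{y,0+}$ and $G'_y/G'_{y,0+}$.
We identify these three groups.
\item[(T2)] Each $\Gamma_y$-orbit in $\cB$ meets $\cD$ in exactly one point.
\item[(T3)] For $x\in\cA$, the stabilizer $\Gamma_{y,x}$ of $x$ in $\Gamma_y$ is the finite group generated by
$\bT(k)$ and the $U_\psi$ with $\psi(y)\le0\le\psi(x)$.
Given a positive system of roots that contains every root positive on $x-y$,
those of these $U_\psi$ with $\dot\psi$ positive generate a Sylow $p$-subgroup.
\end{enumerate}
The group $\Gamma_{y,x}$ depends only on the facet $\tau$ of $x$, and we also write $\Gamma_{y,\tau}$.

Put $\cS=C_c^\infty(\Gamma\backslash(G\times G'))$.
Since $\bG$ is split and $k[t,t^{-1}]$ is a principal ideal domain, this is the space of
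compactly supported smooth automorphic functions over $k(t)$ that are right invariant under the integral points
at all places other than $0$ and $\infty$.
By (T1), restriction to $G\times\{1\}$ identifies the $G'_{y,0+}$-fixed vectors in $\cS$ with
$C_c^\infty(\Gamma_y^+\backslash G)$. The group $L_y$ acts on this space by left translation.

\begin{defn}
For a representation $\pi$ of $G$ of finite length, put
\begin{gather*}
R^i_y(\pi)=\Ext^i_G(\pi,\cS)^{G'_{y,0+}}=\Ext^i_G\bigl(\pi,C_c^\infty(\Gamma_y^+\backslash G)\bigr),\\
a_{\pi,y}(l)=\sum_i(-1)^i\tr\bigl(l^{-1}\mid R^i_y(\pi)\bigr)\qquad(l\in L_y).
\end{gather*}
\end{defn}

We shall see in Proposition \ref{prop:finite} that $\bigoplus_iR^i_y(\pi)$ is finite-dimensional.
Thus $a_{\pi,y}$ is a virtual character. It is additive in $\pi$, and so is defined for combinations.

\begin{lemma}\label{lem:cusp}
Suppose that $\pi$ is supercuspidal. Then $R_y^i(\pi)=0$ for $i>0$, so $a_{\pi,y}$ is a true character.
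\begin{enumerate}
\item If $\pi$ is irreducible, then $R^0_y(\pi)=\bigoplus_\Pi m(\Pi)\,\Pi_\infty^{G'_{y,0+}}$.
Here $\Pi$ runs over the cuspidal automorphic representations that are unramified outside $\{0,\infty\}$
and have $\Pi_0\cong\pi$, and $m(\Pi)$ is the multiplicity of $\Pi$ in the cusp forms.
\item If $\pi=\cInd_J^G\lambda$, with $J$ compact and open, then $a_{\pi,y}$ is the character of
\[
\bigoplus_{g\in\Gamma_y\backslash G/J}\Ind_{Q_g}^{L_y}\bigl({}^g\lambda\bigr)^{\Gamma_y^+\cap{}^gJ},
\]
where $Q_g$ is the image of $\Gamma_y\cap{}^gJ$ in $L_y$. Only finitely many summands are non-zero.
\end{enumerate}
\end{lemma}

\begin{proof}
As $G$ has finite centre, $\pi$ is projective.
The image of a $G$-map $\pi\to\cS$ consists of cusp forms,
because each value of a constant term factors through a Jacquet module of $\pi$.
Conversely, cusp forms have compact support and form a semisimple module \cite{Ha}. This gives (1).

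For (2), Frobenius reciprocity identifies $R^0_y(\pi)$ with the direct sum, over $g\in\Gamma_y^+\backslash G/J$,
of the spaces of $(\Gamma_y^+\cap{}^gJ)$-invariant linear forms on ${}^g\lambda$.
Collect the terms in each $(\Gamma_y,J)$-double coset and take duals.
The finiteness comes from Proposition \ref{prop:finite}.
\end{proof}

\section{Vanishing results}\label{sec:vanishing}

In this section, $\pi$ has finite length and depth at most $e$, where $e\ge0$ is an integer,
and $V_x=\pi^{G_{x,e+}}$.
Fix a finite-dimensional representation $E$ of $L_y$, and inflate it to $\Gamma_y$.
For $x$ in a facet $\tau\subseteq\cD$, put
\[
\cF_x=\cF_\tau=\Hom_{\Gamma_{y,\tau}}(V_\tau,E).
\]
If $\sigma\le\tau$, then $\Gamma_{y,\tau}\subseteq\Gamma_{y,\sigma}$ and $V_\tau\subseteq V_\sigma$,
so restriction gives a map $\cF_\sigma\to\cF_\tau$.
These are the stalks and generization maps of a constructible sheaf $\cF$ on $\cD$.
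If $X\subseteq\cD$ is a locally closed union of facets, then $H^\bullet_c(X,\cF)$ is computed by the complex
of finitely supported cochains $\bigoplus_{\tau\subseteq X}\cF_\tau$.
For this and the other elementary facts about sheaves used below, see \cite[Chapters II and VIII]{KS}.

\begin{lemma}\label{lem:sheaf}
We have $(R^i_y(\pi)\otimes E)^{L_y}\cong H^i_c(\cD,\cF)$.
\end{lemma}

\begin{proof}
Compute $\Ext$ with the resolution (R1).
Evaluation at $1$ identifies the $G$-maps $\varphi\colon C_i\to C^\infty(\Gamma_y^+\backslash G)$
with the $\Gamma_y^+$-invariant linear forms $\ell$ on $C_i$, by the rule $\varphi(v)(g)=\ell(gv)$.
Facets have compact open stabilizers, there are finitely many $G$-orbits of them, and each $V_\sigma$ is finite-dimensional.
Hence $\varphi$ takes values in $C_c^\infty(\Gamma_y^+\backslash G)$ if and only if $\ell$ is supported
on finitely many $\Gamma_y^+$-orbits of facets.
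Left translation by $L_y$ corresponds to the contragredient action on linear forms.

Tensoring with $E$ and taking $L_y$-invariants is exact.
It produces the complex of $\Gamma_y$-maps $C_i\to E$ supported on finitely many $\Gamma_y$-orbits of facets.
By (T2), and since $\cD$ is a subcomplex, restriction to $\cD$ identifies this with $\bigoplus_{\tau\subseteq\cD}\cF_\tau$.
\end{proof}

\begin{lemma}\label{lem:step}
Let $x\in\cD$ and $v\in\cA$, and suppose that $x'=x+\varepsilon v$ lies in $\cD$ for small $\varepsilon>0$.
Assume that
\begin{equation}\label{eq:far}
\alpha(x-y)>e\quad\text{for every root $\alpha$ with $\alpha(v)>0$.}
\end{equation}
Then, for small $\varepsilon>0$, the map $\cF_x\to\cF_{x'}$ is an isomorphism.
\end{lemma}

\begin{proof}
If $\psi(x)\ge0>\psi(x')$, then $\psi(x)=0$ and $\dot\psi(v)<0$.
Applying \eqref{eq:far} to $-\dot\psi$ gives $\psi(y)=-\dot\psi(x-y)>0$.
By (T3), therefore, $\Gamma_{y,x'}=\Gamma_{y,x}$.
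Put $N=\Gamma_{y,x}\cap\Gamma_y^+$. This is a finite normal subgroup of $\Gamma_{y,x}$ that acts trivially on $E$.

The group $G_{x',e+}$ is generated by $G_{x,e+}$ and the $U_\psi$ with $\psi(x)=e$ and $\dot\psi(v)>0$.
For such a $\psi$ we have $\psi(x)\ge0$ and $\psi(y)=e-\dot\psi(x-y)<0$, so $U_\psi\subseteq N$.
It follows that $V_x^N\subseteq V_{x'}$, and hence that $V_x^N=V_{x'}^N$.
An equivariant map from $V_x$ or $V_{x'}$ to $E$ factors through the projection onto the $N$-fixed vectors.
Both stalks are thus equal to $\Hom_{\Gamma_{y,x}}(V_x^N,E)$.
\end{proof}

\begin{lemma}\label{lem:lines}
Let $X\subseteq\cD$ be locally closed, with a homeomorphism $X\cong S\times[0,\infty)$.
Suppose that each $\{s\}\times[0,\infty)$ corresponds to a closed half-line $x_0+\mathbb R_{\ge0}v$,
and that \eqref{eq:far} holds at every point $x$ of this half-line.
Then $H_c^\bullet(X,\cF)=0$.
\end{lemma}

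\begin{proof}
By base change for the direct image with compact supports along $X\to S$, we may assume that $X$ is a single half-line.
Cut it into half-open intervals $[b_j,b_{j+1})$, with $b_0=0$ and $b_j\to\infty$, so that each $(b_j,b_{j+1})$ lies in one facet.
By Lemma \ref{lem:step}, $\cF$ is constant on $[b_j,b_{j+1})$.
A constant sheaf on a half-open interval has no compactly supported cohomology.
By induction the same is true of $\cF$ on each $[0,b_j)$, and we pass to the direct limit.
\end{proof}

Choose simple roots $\alpha_1,\dots,\alpha_n$, with fundamental coweights $\omega_1,\dots,\omega_n$.
For $x\in\cA$, let $x^+$ be its dominant conjugate under the finite Weyl group $W$.
For a positive integer $M$, put
\[
\Omega_M=\{x\in\cD:\alpha_i(x^+)<M\text{ for all $i$}\}.
\]
This is a finite union of facets, and is open in $\cD$.

\begin{prop}\label{prop:finite}
The space $\bigoplus_iR^i_y(\pi)$ is finite-dimensional.
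If $M>e+\max_\alpha|\alpha(y)|$, then, for every class function $f$ on $L_y$, inflated to $\Gamma_y$,
\begin{equation}\label{eq:finite}
\frac1{|L_y|}\sum_{l\in L_y}a_{\pi,y}(l)f(l)
=\sum_{\tau\subseteq\Omega_M}\frac{(-1)^{\dim\tau}}{|\Gamma_{y,\tau}|}
\sum_{\gamma\in\Gamma_{y,\tau}}f(\gamma)\,\frac{\Theta_\pi([\gamma G_{\tau,e+}])}{\meas(G_{\tau,e+})}.
\end{equation}
\end{prop}

\begin{proof}
We claim that $H_c^\bullet(\cD\smallsetminus\Omega_M,\cF)=0$.
The apartment is the disjoint union of the open faces of the Weyl chambers. Such a face has the form
\[
c=\Bigl\{\sum_{j\in J}b_j\,w\omega_j:b_j>0\Bigr\},\qquad w\in W,\quad J\subseteq\{1,\dots,n\}.
\]
For $i\in J$, let $Z_{c,i}$ be the subset of $c$ on which $b_i\ge M$, and $b_j<M$ for all $j\in J$ with $j<i$.
The sets $Z_{c,i}\cap\cD$ partition $\cD\smallsetminus\Omega_M$.
Ordered first by $\dim c$ and then by $i$, they are the successive differences of a finite filtration by closed subsets.
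It is therefore enough to treat one of them.

The coordinate $b_i$ exhibits $Z_{c,i}$ as a product with a closed half-line in the direction $v=w\omega_i$.
If $\alpha(v)>0$, then $w^{-1}\alpha$ is a positive root that involves $\alpha_i$.
So, for $x\in Z_{c,i}$, we have $\alpha(x)\ge M$ and $\alpha(x-y)>e$. This is \eqref{eq:far}.

Each of the half-lines is contained in $\cD$ or disjoint from it.
Indeed, if $\psi(y)=0$, then $\psi(x)=\dot\psi(x-y)$.
This is constant along the half-line if $\dot\psi(v)=0$, and otherwise has the sign of $\dot\psi(v)$ throughout.
Lemma \ref{lem:lines} now applies to $Z_{c,i}\cap\cD$, and the claim follows.

By Lemma \ref{lem:sheaf}, we conclude that $(R^i_y(\pi)\otimes E)^{L_y}\cong H^i_c(\Omega_M,\cF)$.
Taking for $E$ the regular representation gives the first assertion.
Taking Euler characteristics gives
\[
\sum_i(-1)^i\dim(R^i_y(\pi)\otimes E)^{L_y}
=\sum_{\tau\subseteq\Omega_M}(-1)^{\dim\tau}\dim\Hom_{\Gamma_{y,\tau}}(V_\tau,E).
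\]
Since $\tr(\gamma\mid V_\tau)=\Theta_\pi([\gamma G_{\tau,e+}])/\meas(G_{\tau,e+})$,
this is \eqref{eq:finite} with $f$ the character of the contragredient of $E$.
Such functions span the class functions.
\end{proof}

\section{Dependence on the germ}\label{sec:germ}

The left-hand side of \eqref{eq:finite} does not involve $e$.
We exploit this by letting $e$ grow.

\begin{lemma}\label{lem:deep}
Let $x\in\cA$, and let $\gamma\in\Gamma_{y,x}$ have unipotent image in $L_y$.
For each integer $e>0$, there is a point $z\in\cB$ such that $\gamma G_{x,e+}\subseteq G_{z,e/h}$.
\end{lemma}

\begin{proof}
The finite group $\Gamma_{y,x}\cap\Gamma_y^+$ lies in the pro-$p$ group $G'_{y,0+}$, so the order of $\gamma$ is a power of $p$.
Choose a positive system as in (T3).
Since $\Gamma_{y,x}$ normalizes $G_{x,e+}$, we may conjugate $\gamma$ into the Sylow subgroup described there.
Thus $\gamma$ is a product of elements of groups $U_\psi$ with $\psi(x)\ge0$ and $\dot\psi$ positive.

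Let $\xi\in\cA$ take the value $1$ on each simple root of this positive system, and put $z=x+(e/h)\xi$.
For the affine roots just mentioned, $\psi(z)\ge e/h$, so $\gamma\in G_{z,e/h}$.
If instead $\psi$ is any affine root with $\psi(x)>e$, then $\psi(z)>e-(h-1)e/h=e/h$.
The torus part of $G_{x,e+}$ also lies in $G_{z,e/h}$.
Hence $G_{x,e+}\subseteq G_{z,e/h}$.
\end{proof}

\begin{prop}\label{prop:germ}
Let $\pi$ be a combination whose character vanishes on a neighbourhood of $1$.
Then $a_{\pi,y}$ vanishes at all unipotent elements of $L_y$.
\end{prop}

\begin{proof}
Every point of $\cB$ is conjugate to a point of a fixed closed alcove.
As $r\to\infty$, the groups $G_{z,r}$, for $z$ in that alcove, shrink uniformly to $\{1\}$.
So there is an $r>0$ such that $\Theta_\pi$ vanishes on $G_{z,r}$ for all $z\in\cB$.

Choose an integer $e\ge hr$ that bounds the depths of the constituents of $\pi$.
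By linearity, \eqref{eq:finite} holds for $\pi$ when $M$ is large.
Take for $f$ the characteristic function of a unipotent class.
By Lemma \ref{lem:deep}, every term on the right-hand side is zero.
\end{proof}

\section{Depth zero}\label{sec:zero}

\begin{prop}\label{prop:zero}
If $\rho$ has finite length and depth zero, then $a_{\rho,y}=(-1)^nD\theta_{\rho,y}$.
\end{prop}

\begin{proof}
We use \S\ref{sec:vanishing} with $\pi=\rho$ and $e=0$.
Let $\sigma$ be the facet of $y$, and $\cC$ the union of the facets $\tau\subseteq\cA$ with $\sigma\le\tau$.
This is a bounded, open, convex neighbourhood of $y$ in $\cA$.
Therefore $\cD\smallsetminus\cC$ is the product of $[0,\infty)$ with the set of rays from $y$ in $\cD$,
each ray meeting it in a closed half-line.
At a point $x$ of such a half-line, the direction $v$ is a positive multiple of $x-y$.
So \eqref{eq:far} holds, because $e=0$.
By Lemma \ref{lem:lines}, $H^\bullet_c(\cD,\cF)=H_c^\bullet(\cD\cap\cC,\cF)$.

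The facets $\tau\subseteq\cD\cap\cC$ correspond to the standard parabolic subgroups $P$ of $L_y$,
with $\dim\tau=n-r(P)$.
An affine root that is negative at $y$ is negative on $\cC$, so (T3) gives $\Gamma_{y,\tau}=P$.
Also $V_\tau=V_y^{U_P}$. By Lemma \ref{lem:sheaf} and Frobenius reciprocity,
\[
\sum_i(-1)^i\dim(R_y^i(\rho)\otimes E)^{L_y}
=\sum_P(-1)^{n-r(P)}\dim\Hom_{L_y}\bigl(\Ind_P^{L_y}V_y^{U_P},E\bigr).
\]
The left-hand side is the inner product of $a_{\rho,y}$ with the character of $E$,
and the right-hand side is that of $(-1)^nD\theta_{\rho,y}$. As $E$ is arbitrary, the result follows.
\end{proof}

\section{The full character formula}\label{sec:full}

\subsection{Reciprocity}
We first state the result in a form that is valid for every $p$.

\begin{thm}\label{thm:any-p}
Let $\pi$ have finite length, and let $\rho$ be a combination of depth-zero representations
such that $\Theta_\pi=\Theta_\rho$ near $1$.
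Then, for all $y\in\cA$ and all unipotent $u\in L_y$,
\[
\theta_{\rho,y}(u)=(-1)^n(Da_{\pi,y})(u).
\]
\end{thm}

\begin{proof}
Proposition \ref{prop:germ}, applied to $\pi-\rho$, and Proposition \ref{prop:zero} show that
$a_{\pi,y}=a_{\rho,y}=(-1)^nD\theta_{\rho,y}$ on unipotent elements.
Apply the involution $D$, recalling that the unipotent values of a dual depend only on unipotent values.
\end{proof}

To produce $\rho$, we use the test functions of Barbasch--Moy \cite{BM} and DeBacker \cite{De1}.
Fix an alcove $C\subseteq\cA$. Let $\mathcal T$ be the span of the functions $[uG_{y,0+}]$,
for $y\in\bar C$ and $u\in L_y$ unipotent.
This is a finite-dimensional subspace of $C_c^\infty(G_{0+})$.

\begin{lemma}\label{lem:test}
Assume Hypothesis \ref{hyp}. There are functions $f_\cO\in\mathcal T$ such that the matrix
$\bigl(\hat\mu_{\cO'}(f_\cO\circ\mexp)\bigr)_{\cO,\cO'}$ is triangular, with non-zero diagonal,
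when the orbits are ordered by dimension.
\end{lemma}

\begin{proof}
Fix $0<r<1/h$. Given $\cO$, choose $x$ and $X$ as in Hypothesis \ref{hyp}(3), with $s=-r$.
We may assume that $x\in\bar C$.
The function whose Fourier transform is $[X+\fg_{x,(-r)+}]$ is supported in $\fg_{x,r}$ and invariant under $\fg_{x,r+}$.
By Hypothesis \ref{hyp}(1), it equals $f_\cO\circ\mexp$ for a function $f_\cO$ on $G_{x,r}/G_{x,r+}$.
The assertion about the matrix follows from the choice of $X$. It remains to show that $f_\cO\in\mathcal T$.

The simple affine roots $\psi_i$ of a simple factor satisfy a relation $\sum n_i\psi_i=1$,
with $n_i$ positive integers and $\sum n_i\le h$.
So at least one of them exceeds $r$ at $x$.
Hence there is a point $y\in\bar C$ at which a simple affine root $\psi_i$ vanishes exactly when $\psi_i(x)\le r$.
An affine root that is positive at $y$ is a sum of simple affine roots, one of which exceeds $r$ at $x$.
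As also $r<1$, we obtain $G_{y,0+}\subseteq G_{x,r+}$.
On the other hand, $G_{x,r}\subseteq G_{C,0+}$, and the image of $G_{C,0+}$ in $L_y$ consists of unipotent elements.
Thus $f_\cO\in\mathcal T$.
\end{proof}

\begin{lemma}\label{lem:shadow}
Assume Hypothesis \ref{hyp}. For each irreducible $\pi$, there is a combination $\rho$ of depth-zero representations
such that $\Theta_\pi^\flat=\Theta_\rho$ on $G_{0+}$.
\end{lemma}

\begin{proof}
Suppose that $f\in\mathcal T$ has trace zero in every irreducible representation of depth zero.
An irreducible representation of positive depth has no non-zero $G_{y,0+}$-fixed vectors,
so $f$ has trace zero in all irreducible representations.
Kazhdan's density theorem, which holds for split groups in positive characteristic \cite[Theorem B]{Ka},
says that $f$ is then a sum of commutators.
Hence the invariant distribution $\Theta_\pi^\flat$ kills $f$.

Since $\mathcal T$ is finite-dimensional, it follows that $\Theta_\pi^\flat$ agrees on $\mathcal T$ with $\Theta_\rho$,
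for some combination $\rho$ of depth-zero representations.
By Hypothesis \ref{hyp}(2), the restriction of $(\Theta_\pi^\flat-\Theta_\rho)\circ\mexp$ to $\fg_{0+}$
is a linear combination of the $\hat\mu_\cO$.
By Lemma \ref{lem:test}, its coefficients are all zero.
\end{proof}

Any facet of $\cB$ has the form $\sigma=g\tau$, with $g\in G$ and $\tau\subseteq\cA$.
For $\gamma\in G_{0+}$ stabilizing $\sigma$, let $a_{\pi,\sigma}(\gamma)$ and $Da_{\pi,\sigma}(\gamma)$ be the values of
$a_{\pi,y}$ and $Da_{\pi,y}$, for $y\in\tau$, at the image of $g^{-1}\gamma g$ in $L_y$.
Under Hypothesis \ref{hyp}, Lemma \ref{lem:shadow} and Theorem \ref{thm:any-p} express these numbers in terms of
$\theta_{\rho,\sigma}$, so they do not depend on the choice of $g$ and $\tau$.

\begin{thm}\label{thm:main}
Assume Hypothesis \ref{hyp}, and let $\pi$ be an irreducible representation of $G$, of depth $d$.
\begin{enumerate}
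\item For all $y\in\cA$ and all unipotent $u\in L_y$,
\[
\sum_\cO c_\cO(\pi)\,\frac{\hat\mu_\cO([uG_{y,0+}]\circ\mexp)}{\meas(G_{y,0+})}=(-1)^n(Da_{\pi,y})(u).
\]
These equations determine the coefficients $c_\cO(\pi)$.
Two irreducible representations have the same character near $1$ if and only if,
for every $y$, their functions $a_{\pi,y}$ agree on unipotent elements.
\item If $K\subseteq G_{d+}$ is a compact open subgroup and $f\in C_c^\infty(K)$, then
\[
\Theta_\pi(f)=\int_Kf(\gamma)\sum_{\sigma\subseteq\Sigma,\ \gamma\sigma=\sigma}(-1)^{n-\dim\sigma}Da_{\pi,\sigma}(\gamma)\,d\gamma
\]
for all sufficiently large $K$-stable finite convex subcomplexes $\Sigma$ of $\cB$.
\item If $\gamma\in G_{d+}$ is regular semisimple and elliptic, then
\[
\Theta_\pi(\gamma)=\sum_{\gamma\sigma=\sigma}(-1)^{\dim\sigma}a_{\pi,\sigma}(\gamma).
\]
\end{enumerate}
\end{thm}

\begin{proof}
Let $\rho$ be as in Lemma \ref{lem:shadow}.
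By Hypothesis \ref{hyp}(2), $\Theta_\pi=\Theta_\rho$ on $G_{d+}$, so Theorem \ref{thm:any-p} applies.
The left-hand side in (1) is $\Theta_\rho([uG_{y,0+}])/\meas(G_{y,0+})=\theta_{\rho,y}(u)$, which proves the formula.
The formula gives the value of $\Theta^\flat_\pi$ on each $f_\cO$,
and Lemma \ref{lem:test} turns these values into a triangular system for the $c_\cO(\pi)$.
This and Proposition \ref{prop:germ} prove the rest of (1).
Statement (2) is (R2) for $\rho$, combined with Theorem \ref{thm:any-p}.

In (3), the element $\gamma$ stabilizes only finitely many facets (see \cite[\S III.4]{SS}), and it fixes them pointwise.
Its fixed-point set is convex, so all elements close enough to $\gamma$ have the same fixed-point set,
and the same images in the corresponding reductive quotients.
By (R2),
\[
\Theta_\pi(\gamma)=\Theta_\rho(\gamma)=\sum_{\gamma\tau=\tau}(-1)^{\dim\tau}\theta_{\rho,\tau}(\gamma).
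\]
The parabolic subgroups of the reductive quotient at $\sigma$ that contain the image of $\gamma$
correspond to the fixed facets $\tau\ge\sigma$. So Theorem \ref{thm:any-p} and \eqref{eq:D} give
\[
a_{\pi,\sigma}(\gamma)=(-1)^nD\theta_{\rho,\sigma}(\gamma)
=\sum_{\tau\ge\sigma,\ \gamma\tau=\tau}(-1)^{\dim\tau}\theta_{\rho,\tau}(\gamma).
\]
Multiply by $(-1)^{\dim\sigma}$ and sum over the fixed facets $\sigma$.
Since $\sum_{\sigma\le\tau}(-1)^{\dim\sigma}=1$ for each $\tau$, the result is $\Theta_\pi(\gamma)$.
\end{proof}

\subsection{Consequences}
For supercuspidal $\pi$, the function $a_{\pi,y}$ is a true character,
so Theorem \ref{thm:main} imposes inequalities on the coefficients $c_\cO(\pi)$. Here is the simplest one.

\begin{cor}\label{cor:ehrhart}
Assume Hypothesis \ref{hyp}. Let $\pi$ be irreducible of depth $d$, and let $y$ lie in an alcove.
There is a polynomial $P_\pi$ such that $\dim\pi^{G_{y,m+}}=P_\pi(q^m)$ for all even integers $m\ge d$, and
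\[
P_\pi(1)=(-1)^n\sum_i(-1)^i\dim R^i_y(\pi).
\]
If $\pi$ is supercuspidal, then $(-1)^nP_\pi(1)$ is the multiplicity of $\pi$ in the cusp forms
that are unramified outside $\{0,\infty\}$ and fixed by a pro-$p$ Iwahori subgroup at $\infty$.
In particular, it is a non-negative integer.
\end{cor}

\begin{proof}
Put $P_\pi(X)=\sum_\cO c_\cO(\pi)\,\mu_\cO([\fg_{y,0}])\,X^{\dim\cO/2}$.
For every even $m\ge0$,
\[
\frac{\Theta^\flat_\pi([G_{y,m+}])}{\meas(G_{y,m+})}=\sum_\cO c_\cO(\pi)\,\mu_\cO([\fg_{y,-m}])=P_\pi(q^m).
\]
If $m\ge d$, then the left-hand side is $\dim\pi^{G_{y,m+}}$.
If $m=0$, then it is $(-1)^na_{\pi,y}(1)$ by Theorem \ref{thm:main}(1), since $L_y$ is a torus and $D$ is the identity.
The last assertions follow from Lemma \ref{lem:cusp}(1).
\end{proof}

By V.~Lafforgue's theorem \cite{VL}, the space in Lemma \ref{lem:cusp}(1) is a direct sum of $L_y$-stable subspaces
indexed by local systems on $\mathbb G_m$ for the dual group.
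Theorem \ref{thm:main} thus writes the expansion of a supercuspidal character as a sum of contributions of local systems.
For $\PGL_N$ the contributions are known exactly.

Let $\bG=\PGL_N$, with $p$ arbitrary, and let $\mathbf P_\lambda$ be the standard parabolic subgroup
attached to a partition $\lambda$ of $N$.
For each irreducible $\pi$, there are unique integers $c_\lambda(\pi)$ such that $\Theta_\pi$ agrees near $1$
with the character of $\sum_\lambda c_\lambda(\pi)\Ind_{\mathbf P_\lambda(F)}^G\mathbf 1$, the induction being unnormalized \cite{HV}.
Fix a prime $\ell\ne p$ and an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$.

\begin{cor}\label{cor:pgl}
Let $\pi$ be an irreducible supercuspidal representation of $\PGL_N(F)$.
Let $\cL$ run over the isomorphism classes of $\ell$-adic local systems of rank $N$ on $\mathbb G_{m,k}$
that have trivial determinant, restrict at $0$ to the Langlands parameter of $\pi$, and are tame at $\infty$.
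Let $\rho_\cL$ be the representation of $G'$ whose parameter is the restriction of $\cL$ at $\infty$,
and $\theta_\cL$ the character of $\bG(k)$ on the vectors in $\rho_\cL$ fixed by the first congruence subgroup.
Then
\[
\sum_\lambda c_\lambda(\pi)\Ind_{\mathbf P_\lambda(k)}^{\bG(k)}\mathbf 1=(-1)^{N-1}\sum_\cL D\theta_\cL
\]
on the unipotent elements of $\bG(k)$. This identity determines all the $c_\lambda(\pi)$.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:any-p} with $y=0$ and $\rho=\sum_\lambda c_\lambda(\pi)\Ind_{\mathbf P_\lambda(F)}^G\mathbf 1$.
The Iwasawa decomposition shows that $\theta_{\rho,0}$ is the left-hand side.
The local systems in question are irreducible, since the parameter of $\pi$ is.
Depth zero corresponds to tame ramification.
So Lemma \ref{lem:cusp}(1), multiplicity one and the global Langlands correspondence \cite{LL} give
$a_{\pi,0}(l)=\sum_\cL\theta_\cL(l^{-1})$.
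Each unipotent element of $\bG(k)$ is conjugate to its inverse, and the identity follows.
Finally, the characters $\Ind_{\mathbf P_\lambda(k)}^{\bG(k)}\mathbf 1$ are linearly independent on the unipotent set,
since they span the same space there as the Green functions.
\end{proof}

We end with a case in which the sum in Lemma \ref{lem:cusp}(2) has one term.

\begin{example}
Let $\bG$ be simply connected and almost simple, and assume Hypothesis \ref{hyp}.
Let $\lambda$ be an affine generic character of $J=G_{C,0+}$, in the sense of \cite{GR};
in particular, $\lambda$ is non-trivial on $U_\psi$ for every simple affine root $\psi$ of $C$.
Then $\pi=\cInd_J^G\lambda$ is a finite sum of simple supercuspidal representations, of depth $1/h$.

Take $y\in\bar C$, and choose $\cD$ to contain $C$.
By (T2), and since $\bT(k)\subseteq\Gamma_y$, the double cosets $\Gamma_y\backslash G/J$ correspond to the alcoves in $\cD$.
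We now argue as in \cite{HNY}.
An alcove $gC\ne C$ in $\cD$, with $g$ normalizing $\bT$, does not have $y$ in its closure.
So one of its simple affine roots $\psi$ is negative at $y$.
Then $U_\psi\subseteq\Gamma_y^+\cap{}^gJ$, and ${}^g\lambda$ is non-trivial on $U_\psi$, so the alcove contributes nothing.
For $C$ itself, $\Gamma_y\cap J$ is a maximal unipotent subgroup $U$ of $L_y$.
Hence $a_{\pi,y}$ is the Gelfand--Graev character $\Ind_U^{L_y}\lambda$.

Theorem \ref{thm:main} therefore gives $\Theta_\pi$ on all of $G_{(1/h)+}$ in terms of Gelfand--Graev characters, in every type.
(Values on split tori were computed for some groups in \cite{Ad}.)
At an elliptic element, $\Theta_\pi$ is the alternating sum of these characters over the fixed facets.
For $\SL_2$, this sum is $-(q+1)$ plus an integer multiple of a quadratic Gauss sum.
This agrees with the known constant term $-(q+1)/2$ of each of the two summands of $\pi$.
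\end{example}

\end{document}
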